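\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Punctured BMO and the singular values of commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a non-degenerate singular integral operator on $\R^n$, $n\ge2$. We determine every singular value of $[T,M_b]$, up to constants independent of the symbol and of the index. The $k$-th singular value is comparable to the smallest $BMO$ norm of $b$ on the complement of $k-1$ points, and also to the $K$-functional of $b$ for the couple $(BMO,\dot W^1_n)$ at $k^{-1/n}$. This characterizes the membership of commutators in every operator ideal and describes, up to equivalence, all their possible sequences of singular values.

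The estimate extends to metric spaces with a Poincar\'e inequality, and to spaces with the combinatorial Loewner property. On the Sierpi\'nski carpet it shows that the Janson--Wolff cut-point is the conformal dimension, and identifies the endpoint space. Conversely, on an annularly connected doubling space, the quantitative Janson--Wolff phenomenon and its weak-type endpoint together force the combinatorial Loewner property.

The main tool is a decomposition of functions whose mean oscillation is bounded away from a finite set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theory of commutators of singular integrals has been modelled on that of Hankel operators. Nehari \cite{Ne} described the bounded Hankel operators, and Peller \cite{Pe} those in the Schatten classes. The theorem of Adamyan, Arov and Krein \cite{AAK} is finer, since it gives each singular value. The $k$-th one is the distance from the symbol to the bounded functions that extend meromorphically to the disc with fewer than $k$ poles.

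In higher dimensions, boundedness of commutators was characterized by Coifman, Rochberg and Weiss \cite{CRW}, compactness by Uchiyama \cite{U}, and Schatten class membership by Janson and Wolff \cite{JW}. Rochberg and Semmes \cite{RS} treated the Schatten--Lorentz classes. Their weak-type endpoint space was identified with a Sobolev space in \cite{CST}; see also \cite{LMSZ}. Wei and Zhang \cite{WZ} obtained the strong-type and weak-type characterizations for general H\"older kernels, and Hyt\"onen \cite{H1} obtained them on metric spaces. These characterizations concern a norm of the whole sequence of singular values. Our purpose is to find each term of the sequence, and to determine the geometry responsible for its rate of decay.

We first fix the setting. Let $T\in B(L_2(\R^n))$ be represented off the diagonal by a kernel $K$. With $d(x,y)=|x-y|$, Lebesgue measure $\mu$ and $V(x,y)=\mu(B(x,d(x,y)))$, we assume that
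\begin{equation}\label{standard}
\begin{cases}
|K(x,y)|\le \dfrac{C}{V(x,y)},\\[2mm]
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le \dfrac{C}{V(x,y)}\Big(\dfrac{d(x,x')}{d(x,y)}\Big)^{\alpha}
\end{cases}
\end{equation}
for $d(x,y)>2d(x,x')$ and some $\alpha\in(0,1]$. We call $T$ \emph{non-degenerate} if there is $c_0\in(0,1)$ such that, for all $y$ and $r>0$, some $x$ satisfies
\begin{equation}\label{nondeg}
r\le d(x,y)\le r/c_0,\qquad |K(x,y)|\ge c_0/\mu(B(y,r)).
\end{equation}
Every nonzero homogeneous convolution kernel obeying \eqref{standard} has this property. For a complex-valued function $b$, let $C_{T,b}=TM_b-M_bT$. Write $b_B=\fint_Bb\,d\mu$ and
\[
MO(b;B)=\fint_B|b-b_B|\,d\mu,\qquad \|b\|_{BMO(\Omega)}=\sup_{B\subset\Omega}MO(b;B),
\]
where $B$ runs over open balls. We omit $\Omega$ when it is the whole space. The singular values of a bounded operator are $s_k(S)=\inf\{\|S-F\|:\operatorname{rank}F<k\}$, $k\ge1$.

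The following theorem collects the known results, in the generality of \cite[Theorems 1.3 and 1.4]{WZ}.

\begin{thm}\label{known}
Let $n\ge2$ and let $T$ be non-degenerate. If $n<p<\infty$, then $C_{T,b}\in S_p$ exactly when $b\in\dot B^{n/p}_{p,p}$. If $p\le n$, then $C_{T,b}\in S_p$ only for constant $b$. Finally, $\|C_{T,b}\|_{S_{n,\infty}}\approx\|\nabla b\|_{L_n}$.
\end{thm}

To state our first main result, define
\begin{equation}\label{betazeta}
\beta_k(b)=\sup_{B_1,\dots,B_k\ \mathrm{disjoint}}\ \min_{\nu\le k}MO(b;B_\nu),\qquad
\zeta_k(b)=\inf_{\#Z<k}\|b\|_{BMO(Z^c)}.
\end{equation}

\begin{thm}\label{main}
Let $n\ge2$ and let $T$ be non-degenerate. For all $b\in BMO$ and all $k\ge1$,
\[
s_k(C_{T,b})\approx\beta_k(b)\approx\zeta_k(b)\approx\inf_{g\in\dot W^1_n}\Big(\|b-g\|_{BMO}+k^{-1/n}\|\nabla g\|_{L_n}\Big),
\]
with constants depending only on $n$ and $T$.
\end{thm}

Thus punctures play the role of the poles in \cite{AAK}. The case $k=1$ is the theorem of Coifman, Rochberg and Weiss, and the limit $k\to\infty$ estimates the essential norm. The restriction $n\ge2$ is necessary: the commutator of the Hilbert transform with a bounded rational function has finite rank.

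\begin{cor}\label{ideals}
Let $n$ and $T$ be as in Theorem \ref{main}, and let $b\in BMO$.
\begin{enumerate}
\item $C_{T,b}$ belongs to a given two-sided ideal of $B(L_2)$ if and only if the diagonal operator with entries $\beta_k(b)$ does.
\item $m^{1/n}s_m(C_{T,b})\lesssim k^{1/n}s_k(C_{T,b})$ whenever $m\le k$.
\item Conversely, if $\sigma_k>0$ is non-increasing and $k^{1/n}\sigma_k$ is non-decreasing, then some $b\in L_\infty$ satisfies $s_k(C_{T,b})\approx\sigma_k$ for all $k$.
\end{enumerate}
\end{cor}

We turn to metric spaces. Throughout, $(X,d)$ is a complete connected metric space of diameter $D\in(0,\infty]$, and $\mu$ is a doubling measure on $X$. Put $R(z;s,t)=\{x:s\le d(x,z)\le t\}$. We always assume that $X$ is \emph{annularly connected}: for some $L\ge2$,
\begin{equation}\label{AC}
\text{any two points of }R(z;t,2t)\text{ are joined by a curve in }R(z;t/L,Lt).
\end{equation}
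Fix $\Delta>0$ such that every ball of radius $R$ is covered by $C(R/r)^\Delta$ balls of radius $r\le R$. We assume that $T\in B(L_2(\mu))$ satisfies \eqref{standard}, and \eqref{nondeg} for $r\le c_0D$. As in \cite{H1}, set
\[
p_0=\max\Big\{1,\Big(\frac12+\frac\alpha\Delta\Big)^{-1}\Big\}<2.
\]
Consider two conditions, each involving an exponent $Q>1$.
\begin{enumerate}
\item[(P)] We have $\mu(B(x,r))\le C(r/R)^Q\mu(B(x,R))$ for $r\le R\le D$, and
\begin{equation}\label{PI}
MO(g;B(x,r))\le Cr\Big(\fint_{B(x,\Lambda r)}(\Lip g)^Q\,d\mu\Big)^{1/Q}
\end{equation}
for Lipschitz $g$, where $\Lip g(x)=\limsup_{y\to x}|g(y)-g(x)|/d(x,y)$.
\item[(L)] $X$ has the combinatorial $Q$-Loewner property of Bourdon and Kleiner \cite{BK1}; see Definition \ref{CLP}.
\end{enumerate}
Condition (P) is the setting of \cite{H1}. It covers, for instance, Carnot groups of homogeneous dimension $Q\ge2$, and it implies \eqref{AC} by \cite{Ko}. Condition (L) does not refer to rectifiable curves, and it holds on many fractals and boundaries of hyperbolic groups \cite{BK1}. The associated Sobolev space $\dot W^Q(X)$, of Korevaar--Schoen type, is defined in \eqref{energy}.

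\begin{thm}\label{metric}
Let $Q>p_0$, and assume {\rm(P)} or {\rm(L)}. For all $b\in BMO$ and $1\le m\le k$,
\[
s_k(C_{T,b})\approx\beta_k(b)\approx\zeta_k(b),\qquad m^{1/Q}s_m(C_{T,b})\lesssim k^{1/Q}s_k(C_{T,b}).
\]
Under {\rm(L)} we also have
\begin{gather}
s_k(C_{T,b})\approx\inf_{g}\Big(\|b-g\|_{BMO}+k^{-1/Q}\|g\|_{\dot W^Q}\Big),\label{Kmetric}\\
\|C_{T,b}\|_{S_{Q,\infty}}\approx\liminf_{k\to\infty}k^{1/Q}s_k(C_{T,b})\approx\|b\|_{\dot W^Q}.\label{endpoint}
\end{gather}
\end{thm}

The next theorem shows that (L) is exactly the right hypothesis. A \emph{cutoff} for a ball $B$ is a Borel function $\psi$ with $\one_B\le\psi\le\one_{2B}$.

\begin{thm}\label{converse}
Let $Q>p_0$. Then {\rm(L)} holds if and only if there is $C$ such that
\begin{enumerate}
\item[(i)] $\|C_{T,b}\|\le Ck^{1/Q}s_k(C_{T,b})$ for all $b\in BMO$ and $k\ge1$, and
\item[(ii)] every ball has a cutoff $\psi$ with $\|C_{T,\psi}\|_{S_{Q,\infty}}\le C$.
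\end{enumerate}
If $\mu$ is Ahlfors $Q$-regular, then {\rm(ii)} always holds, and {\rm(i)} is equivalent to the Poincar\'e inequality \eqref{PI}.
\end{thm}

The square Sierpi\'nski carpet satisfies \eqref{AC}. It has property (L), with $Q$ equal to its Ahlfors regular conformal dimension \cite{BK1,CP}. Moreover $1+\log_32\le Q<\Delta=\log_38$, the strict inequality being due to Keith and Laakso \cite{KL}. Hence $Q>p_0$ when $\alpha\ge1/4$, and we obtain the following.

\begin{cor}\label{carpet}
Let $T$ be a non-degenerate operator with $\alpha\ge1/4$ on the Sierpi\'nski carpet, and let $Q$ be the conformal dimension above. For $b\in BMO$, we have $C_{T,b}\in S_Q$ only if $b$ is constant, and $C_{T,b}\in S_{Q,\infty}$ if and only if $b\in\dot W^Q$. The space $\dot W^Q$ contains a cutoff for every ball. In particular, the cut-point is strictly smaller than the Hausdorff dimension.
\end{cor}

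All these results rest on one decomposition. On $\R^n$ it reads as follows.

\begin{thm}\label{decRn}
Let $n\ge2$ and let $Z\subset\R^n$ consist of $k\ge1$ points. For every locally integrable $b\in BMO(Z^c)$ there is a function $g$ with
\[
\|b-g\|_{BMO(\R^n)}+k^{-1/n}\|\nabla g\|_{L_n}\lesssim_n\|b\|_{BMO(Z^c)}.
\]
\end{thm}

The constant does not depend on the number or the position of the points. A Whitney smoothing of $b$ would spend energy at every scale around every cluster of $Z$. We first subtract a $BMO$ function that removes the drift of $b$ across the annuli separating the clusters. After that, only $O(k)$ Whitney balls carry energy.

Let us compare our theorems with earlier work. The idea that mean oscillations over dyadic cubes model the singular values is due to Rochberg and Semmes \cite{RS}. Our Propositions \ref{upper} and \ref{lower}, which contain averages over the index, are variants of their estimates and those of \cite{H1}. Such averages are harmless in a Lorentz norm, but they have to be removed here. To our knowledge, Theorem \ref{main} is new even for the Riesz transforms. Fang and Xia \cite{FX} proved a lower bound for partial sums of singular values of Hankel operators on the sphere, which is a forerunner of Corollary \ref{ideals}(2). Asymptotics as $k\to\infty$ are studied in \cite{FSZ} and, for general singular integrals, in \cite{H3}. We claim no novelty for the limiting relation \eqref{endpoint} on $\R^n$ or on spaces with a Poincar\'e inequality.

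On metric spaces, the Sobolev endpoint was obtained from a Poincar\'e inequality in \cite{H1,HKo}; see also \cite{H2}, and \cite{BS} for the corresponding weak-type function spaces. The Besov spaces appearing in \cite{H1} are those of Bourdon and Pajot \cite{BP}, whose critical exponents are related to conformal dimension in \cite{BP,BK2}. What is new in Corollary \ref{carpet} is therefore the behaviour at the cut-point itself. The passage between modulus bounds and Poincar\'e inequalities in Sections \ref{suff} and \ref{nec} follows ideas of Heinonen and Koskela \cite{HeK}. Closely related constructions of Sobolev spaces on fractals appear in \cite{MS}. Our counting of scales goes back to \cite{CK}, and the use of annuli as cells of an approximation to \cite{CDPX}. The lower estimate uses the complex median method of \cite{WZ}.

The paper is organized as follows. Section \ref{pre} contains the background, and Section \ref{key} two combinatorial lemmas. Section \ref{dec} establishes the decomposition. In Section \ref{est} we bound singular values from above and below by averages. Section \ref{proofmain} removes the averages and proves the results for $\R^n$ and for condition (P). Sections \ref{suff} and \ref{nec} prove the sufficiency and the necessity of (L).

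We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for two such inequalities. The constants may depend on $X$, $\mu$, $T$ and fixed exponents, but never on $b$, $k$ or $Z$.

\section{Preliminaries}\label{pre}

\subsection{The geometry of $X$}
Balls come with a centre and a radius, and $aB$ is the concentric ball with $a$ times the radius. Closed bounded sets are compact. By connectedness, all spheres of radius less than $D/2$ are nonempty. Hence an annulus $\{t\le d(\cdot,z)<2t\}$ with $4t\le D$ has measure comparable to $\mu(B(z,t))$, and for some $\theta>0$,
\begin{equation}\label{RD}
\mu(B(x,r))\lesssim(r/R)^\theta\mu(B(x,R)),\qquad r\le R\le D.
\end{equation}
Two points $x,y$ at distance $s$ are joined by a curve of diameter $\lesssim s$. To see this, apply \eqref{AC} with $d(z,x)=2s$ or, if no such $z$ exists, with $z$ equidistant from $x$ and $y$.

We use the John--Nirenberg inequality and the commutator theorem \cite{CRW,BC}:
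\begin{equation}\label{CRW}
\|C_{T,b}\|_{B(L_2)}\lesssim\|b\|_{BMO}.
\end{equation}

\begin{rem}
Non-degenerate operators with $\alpha=1$ exist on every such $X$. Let $S_t$ be Coifman's approximation of the identity \cite{DJS}. Its kernel is symmetric, nonnegative, Lipschitz at scale $t$, supported in $d(x,y)\le4t$, and comparable to $\mu(B(x,t))^{-1}$ for $d(x,y)\le t$. Also $S_t1=1$. The operator $\sum_{m:\,\sigma^{2m}\le D}(S_{\sigma^{2m}}-S_{\sigma^{2m+1}})$ is bounded by Cotlar's lemma and satisfies \eqref{standard}. If $\sigma$ is small, \eqref{RD} shows that the term $S_t$ dominates its kernel where $d(x,y)=t=\sigma^l$. This gives \eqref{nondeg}.
\end{rem}

\subsection{Dyadic cubes and oscillation numbers}
By \cite{HKa}, there are $\kappa\in(0,1/2)$ and nested Borel partitions $\D_j$ of $X$ such that each $I\in\D_j$ has a centre $x_I$ with
\[
B(x_I,cr_I)\subset I\subset B(x_I,r_I/4),\qquad r_I=C\kappa^j.
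\]
If $D<\infty$, we start from a generation consisting of $X$ alone, with $r_X\approx D$. Let $\D$ be the disjoint union of the generations, let $\hat I$ be the parent of $I$, and put $B_I=B(x_I,r_I)$. Then $B_I\subset B_{\hat I}$. Define
\[
o_I(b)=\Big(\fint_{B_I}|b-b_{B_I}|^2\Big)^{1/2}=\Big(\frac12\fint_{B_I}\fint_{B_I}|b(x)-b(y)|^2\Big)^{1/2}.
\]
Let $o_k^*(b)$ be the non-increasing rearrangement of $(o_I(b))_{I\in\D}$. Thus $o_1^*(b)\approx\|b\|_{BMO}$.

Fix a large constant $A\ge3$. It will be subject to finitely many lower bounds, depending only on $X$, $\mu$ and $T$. For a nonempty finite set $Z$, put $\delta(x)=d(x,Z)$ and
\[
\|b\|_Z=\sup\{MO(b;B(x,r)):Ar\le\delta(x)\},\qquad \lambda_k(b)=\inf_{1\le\#Z\le k}\|b\|_Z.
\]
Define $\beta_k^\circ(b)$ like $\beta_k(b)$, but using only balls of radius at most $3D/A$ whose dilates $\frac A3B_\nu$ are disjoint.

\subsection{Combinatorial modulus and the Sobolev space}
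For $r\in2^{\mathbb Z}$, fix a maximal $r$-separated set $V_r\subset X$ and a Borel partition of $X$ into sets $U_v\subset B(v,r)$, $v\in V_r$. For a weight $\rho:V_r\to[0,\infty)$ and a curve $\gamma$, let
\[
\rho(\gamma)=\sum_{v:\,B(v,r)\cap\gamma\ne\emptyset}\rho(v).
\]
The weight is \emph{admissible} for a family of curves if $\rho(\gamma)\ge1$ for each member. The modulus $\Mod_r$ of the family is the infimum of $\sum_v\rho(v)^Q$ over admissible weights. It is subadditive in the family. We write $\Mod_r(E,F)$ for the modulus of all curves joining $E$ to $F$.

\begin{defn}\label{CLP}
Condition (L) consists of the following two requirements.
\begin{enumerate}
\item[(L1)] For each $a>0$ there is $c(a)>0$ such that $\Mod_r(E,F)\ge c(a)$ for disjoint continua $E,F$ with $r\le t:=\min(\diam E,\diam F)$ and $d(E,F)\le at$.
\item[(L2)] $\Mod_r(\overline B(x,t),X\setminus B(x,at))\le\omega(a)<\infty$ for $r\le t$ and $a>1$, where $\omega(a)\to0$ as $a\to\infty$.
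\end{enumerate}
\end{defn}

Weights and functions correspond to each other. If $\rho(v)=\diam u(B(v,r))$, then $\diam u(\gamma)\le\rho(\gamma)$ for every curve. Conversely, given $\rho$ and a nonempty set $E$, let
\[
u_E(y)=\min\big(1,\ \inf\{\rho(\gamma):\gamma\text{ joins }E\text{ to }y\}\big).
\]
Since nearby points are joined by small curves,
\begin{equation}\label{distance}
\diam u_E(B(v,4r))\le\tilde\rho(v):=\sum_{w:\,d(w,v)\le Cr}\rho(w).
\end{equation}
Finally, for locally integrable $b$ we define
\begin{equation}\label{energy}
\E_r(b)=\sum_{v\in V_r}MO(b;B(v,3r))^Q,\qquad \|b\|_{\dot W^Q}^Q=\sup_{r\le D/100}\E_r(b).
\end{equation}

\section{Some key lemmas}\label{key}

Let $Z$ be a nonempty finite set and let $M\ge2$. We say that a scale $t>0$ is \emph{$M$-quiet} at $z\in Z$ if
\[
Mt\le D\qquad\text{and}\qquad Z\cap B(z,Mt)\subset B(z,t/M).
\]
Given also $a\ge1$, we call a ball $B(x,r)$ \emph{critical} if there are $z\in Z\cap B(x,ar)$ and $t\in[r/a,ar]$ such that $t$ is not $M$-quiet at $z$. A family of balls is \emph{discrete} if its radii are $\lesssim D$ and, for each $a'$, the number of members with centre in $B(x,a't)$ and radius in $[t,2t]$ is bounded uniformly in $x$ and $t$. The family $(B_I)_{I\in\D}$ is discrete.

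\begin{lem}\label{count}
A discrete family contains at most $C\#Z$ critical balls, where $C$ depends only on $a$, $M$ and the constants of discreteness.
\end{lem}

\begin{proof}
Enumerate $Z$ so that each $z_i$, $i\ge2$, is farthest from its predecessors. Let $d_i$ be this distance, with $d_1=\infty$. The sequence $d_i$ is non-increasing.

Consider a critical ball $B(x,r)$, with its $z$ and $t$. Only boundedly many members of the family have $Mt>D$. For the others there is $z'\in Z$ with $u:=d(z,z')\in[t/M,Mt)$. The points $z_i$ with $d_i\ge u/3$ come within distance less than $u/3$ of every point of $Z$. Choose such points near $z$ and near $z'$. They are distinct, and the later one, $z_l$, satisfies $u/3\le d_l\le2u$. Hence $r\approx d_l$ and $d(x,z_l)\lesssim d_l$. Each index $l$ accounts for boundedly many balls.
\end{proof}

\begin{lem}\label{compare}
There is $C$ such that, for all $b\in BMO$ and $k\ge1$,
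\[
\lambda_k(b)\le\beta_k^\circ(b)\le\beta_k(b)\le\zeta_k(b)\lesssim o^*_{\lceil k/C\rceil}(b).
\]
\end{lem}

\begin{proof}
Let $\mathcal F$ consist of the balls of radius at most $3D/A$ with $MO(b;B)>\beta_k^\circ(b)$. Run through a finite subfamily in order of increasing radius, and select a ball if its $\frac A3$-dilate misses those of the balls already selected. Fewer than $k$ balls are selected. Their centres meet the closed ball $\frac{2A}3\overline B$ for every $B$ in the subfamily.

The requirement that a $k$-tuple meet a given compact set is closed in the $k$-th power of the one-point compactification of $X$. By compactness, one set $Z$ with $1\le\#Z\le k$ meets $\frac{2A}3\overline B$ for all $B\in\mathcal F$. No ball $B(x,r)$ with $Ar\le\delta(x)$ then lies in $\mathcal F$. As $\delta\le D$, this proves the first inequality. The second is clear. The third holds because one of $k$ disjoint balls misses any given $k-1$ points.

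For the last inequality, assign to $B=B(x,r)$ the smallest cube $I\ni x$ with $r_I\ge2r$, or the top cube if there is none. Then $B\subset B_I$ and $r\ge\kappa r_I/2$, so $MO(b;B)\lesssim o_I(b)$. Fewer than $m$ cubes have $o_I(b)>o_m^*(b)$. In each of the corresponding balls $B_I$, take a maximal $(\kappa r_I/2)$-separated set. The union $Z$ of these sets has at most $C(m-1)$ points and meets every ball assigned to one of these cubes. Thus $\|b\|_{BMO(Z^c)}\lesssim o_m^*(b)$. Take $m=\lceil k/C\rceil$.
\end{proof}

\section{Decomposition of punctured $BMO$}\label{dec}

Fix a nonempty finite set $Z$, and put $\eps=1/(100A)$. Choose a maximal disjoint family of balls $B(x_i,r_i/3)$ with $x_i\notin Z$ and $r_i=\eps\delta(x_i)$. The \emph{Whitney balls} $B_i=B(x_i,r_i)$ cover $X\setminus Z$ and form a discrete family. The balls $10B_i$ have bounded overlap, and
\begin{equation}\label{inside}
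B(x,\eps\delta(x)/2)\subset2B_i\qquad\text{for }x\in B_i.
\end{equation}
Write $i'\sim i$ if $2B_{i'}$ meets $2B_i$. In that case $r_{i'}\approx r_i$ and $B_{i'}\subset10B_i$. For each $i$, let $\psi_i$ be any cutoff for $B_i$. Set $M=32L$ and $M_1=64M$.

\begin{thm}\label{decomposition}
Let $b$ be locally integrable with $\|b\|_Z\le\lambda$. There is a function $g$ with the following properties.
\begin{enumerate}
\item[(a)] $\|b-g\|_{BMO}\lesssim\lambda$.
\item[(b)] $|g(x)-g(y)|\lesssim\lambda\sum_{i'\sim i}|\psi_{i'}(x)-\psi_{i'}(y)|$ for $x,y\in2B_i$.
\item[(c)] If $t$ is $M_1$-quiet at $z\in Z$, then $g$ is constant on $R(z;t/2,2t)$.
\item[(d)] $g$ is constant near each point of $Z$, and it is constant on $2B_i$ for all but $C\#Z$ indices $i$.
\end{enumerate}
\end{thm}

We call the exceptional balls $B_i$ in (d) \emph{active}.

\begin{proof}
\emph{Step 1: Necks.} Order $Z$ arbitrarily. A \emph{neck} is a pair $(z,j)\in Z\times\mathbb Z$ such that $t=2^j$ is $M$-quiet at $z$ and $z$ is the first point of $Z\cap B(z,Mt)$. Put
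\[
R_{z,j}=\{x:t\le d(x,z)<2t\},\qquad \hat R_{z,j}=R(z;t/8,8t),\qquad m_{z,j}=b_{R_{z,j}}.
\]
If $(z,j)$ and $(z',j')$ are necks with $z\ne z'$, and $t'=2^{j'}$, then
\begin{equation}\label{separate}
\hat R_{z,j}\subset B(z',t'/8)\qquad\text{or}\qquad d(\cdot,z')>8t'\ \text{ on }\hat R_{z,j}.
\end{equation}
Indeed, let $u=d(z,z')$. If $u\ge Mt$, then $u/2\le d(\cdot,z')\le2u$ on $\hat R_{z,j}$. Quietness at $z'$ gives $u<t'/M$ or $u\ge Mt'$, and \eqref{separate} follows. If $u<Mt$, then $u<t/M$ and $z$ precedes $z'$. The latter forces $u\ge Mt'$, and so $d(\cdot,z')\ge t/16>8t'$ on $\hat R_{z,j}$. In particular, the sets $R_{z,j}$ of different necks are disjoint.

For a neck we also have
\begin{equation}\label{neckosc}
\fint_{\hat R_{z,j}}|b-m_{z,j}|\,d\mu\lesssim\lambda,\qquad |m_{z,j-1}-m_{z,j}|\lesssim\lambda.
\end{equation}
By \eqref{AC}, any $x,y\in\hat R_{z,j}$ are joined by a curve in $R(z;t/(8L),8Lt)$. On this annulus $\delta\ge t/(16L)$. Put $s=t/(64LA)$. By doubling, there is a chain of boundedly many points $w$ of the curve, leading from $x$ to $y$ in steps shorter than $3s$. Each satisfies $MO(b;B(w,4s))\le\lambda$. Hence $|b_{B(x,s)}-b_{B(y,s)}|\lesssim\lambda$. Covering $\hat R_{z,j}$ by boundedly many balls $B(x,s)$ gives \eqref{neckosc}.

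\emph{Step 2: Removing the drift.} Define
\[
h=\sum_{\text{necks }(z,j)}(m_{z,j-1}-m_{z,j})\big(\one_{B(z,2^j)}-e_j\big),
\]
where $e_j=1$ for $j\ge0$ and $e_j=0$ for $j<0$. The sum is locally finite on $X\setminus Z$, and converges in $L_1^{\rm loc}$ by \eqref{RD}.

Consider the terms that are not constant on a ball $B=B(x,s)$. They satisfy $|d(x,z)-2^j|<s$. If $2^j\ge2s$, then $x\in\hat R_{z,j}$, so \eqref{separate} allows only boundedly many such terms. If $2^j<2s$, then $d(x,z)<3s$ and $R_{z,j}\subset7B$. For these terms,
\[
\sum\mu(B(z,2^j))\lesssim\sum\mu(R_{z,j})\le\mu(7B).
\]
By \eqref{neckosc}, it follows that
\begin{equation}\label{hbmo}
\|h\|_{BMO}\lesssim\lambda,\qquad \diam h(B(x,s))\lesssim\lambda\quad\text{if }3s\le\delta(x).
\end{equation}
Moreover, \eqref{separate} shows that the only term that varies on $R_{z,j-1}\cup R_{z,j}$ is the one indexed by the neck $(z,j)$. Therefore $m_{z,j}-h$ has a constant value $c_{z,j}$ on $R_{z,j}$, and
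\begin{equation}\label{nodrift}
c_{z,j-1}=c_{z,j}\qquad\text{if both }(z,j-1)\text{ and }(z,j)\text{ are necks}.
\end{equation}

\emph{Step 3: Smoothing.} Put $\gamma_i=c_{z,j}$ if $x_i\in R_{z,j}$ for a neck $(z,j)$, and $\gamma_i=b_{B_i}-h(x_i)$ otherwise. In the first case $10B_i\subset\hat R_{z,j}$, and the two sets have comparable measures. By \eqref{neckosc} and \eqref{hbmo}, in both cases
\begin{equation}\label{gamma}
\fint_{10B_i}|b-h-\gamma_i|\,d\mu\lesssim\lambda.
\end{equation}
Thus $|\gamma_i-\gamma_{i'}|\lesssim\lambda$ for $i'\sim i$. On $X\setminus Z$, define
\[
g=\sum_i\gamma_i\psi_i\Big/\sum_i\psi_i.
\]
The denominator is at least $1$. Subtracting $\gamma_i$, we obtain (b), and also $|g-\gamma_i|\lesssim\lambda$ on $2B_i$.

To prove (a), let $B=B(x,s)$. If $s\le\eps\delta(x)/2$, then both $b$ and $g$ have mean oscillation $\lesssim\lambda$ on $B$, by \eqref{inside}. Otherwise, every $B_i$ meeting $B$ has $r_i\lesssim s$. Summing \eqref{gamma} over these balls gives $\int_B|b-h-g|\lesssim\lambda\mu(B)$. Now use \eqref{hbmo}.

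For (c), let $z_0$ be the first point of $Z\cap B(z,M_1t)$. Since $M_1=64M$, the pair $(z_0,j)$ is a neck whenever $t/8\le2^j\le4t$. If $2B_i$ meets $R(z;t/2,2t)$, then $x_i\in R(z_0;t/4,4t)$, so $x_i$ lies in $R_{z_0,j}$ for one of these necks. By \eqref{nodrift}, all such $\gamma_i$ are equal.

All small scales are quiet, so $g$ is constant on a punctured neighbourhood of each $z\in Z$. We give it that value at $z$. Finally, let $z\in Z$ be nearest to $x_i$. If $g$ is not constant on $2B_i$, then (c) shows that $\delta(x_i)$ is not $M_1$-quiet at $z$. So $B_i$ is critical, and Lemma \ref{count} gives (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{decRn}]
Take $\lambda=\|b\|_{BMO(Z^c)}\ge\|b\|_Z$ and cutoffs with Lipschitz constant $1/r_i$. By (b), $\int_{B_i}|\nabla g|^n\lesssim\lambda^n$. By (d), only $Ck$ balls contribute.
\end{proof}

Next we estimate $g$ on large balls. Let $\D_Z=\{I\in\D:r_I>\eps\delta(x_I)/2\}$. By (b) and \eqref{inside}, $o_I(g)\lesssim\lambda$ for $I\notin\D_Z$.

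\begin{lem}\label{largecubes}
Let $b\in BMO$, $\#Z\le k$ and $0<p<\infty$. The function $g$ of Theorem \ref{decomposition} satisfies
\[
\sum_{I\in\D_Z}o_I(g)^p\lesssim k\lambda^p+\sum_{m\le k}o_m^*(b)^p.
\]
\end{lem}

\begin{proof}
Let $I\in\D_Z$, let $z\in Z$ be nearest to $x_I$, and put $t_l=2^{-l}\cdot3r_I/\eps$. Then $B_I\subset B(z,t_0)$. If every $t_l$, $l\ge0$, is $M_1$-quiet at $z$, then $o_I(g)=0$. Otherwise, let $l$ be the first index for which it is not. If $l=0$, put $J=I$.

If $l\ge1$, let $J$ be the smallest cube containing $z$ with $r_J\ge4t_l$. By (c), $g$ equals a constant $\gamma$ on $R(z;t_l,2t_0)$. This set occupies a fixed proportion of $B_J\supset B(z,3t_l)$, so $|g_{B_J}-\gamma|\lesssim o_J(g)$. By \eqref{RD},
\[
o_I(g)^2\le\frac1{\mu(B_I)}\int_{B_J}|g-\gamma|^2\,d\mu\lesssim2^{-l\theta}o_J(g)^2.
\]
In both cases $B_J$ is critical, with fixed parameters. Each pair $(J,l)$ arises from boundedly many $I$. We sum over $l$ and apply Lemma \ref{count} to get
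\[
\sum_{I\in\D_Z}o_I(g)^p\lesssim\sum_{m\le Ck}o_m^*(g)^p\lesssim\sum_{m\le k}o_m^*(g)^p.
\]
It remains to note that $o_m^*(g)\le o_m^*(b)+C\lambda$ by (a).
\end{proof}

\begin{prop}\label{oscillation}
For $b\in BMO$ and $q>1$, we have $\|b\|_{BMO}\lesssim\lambda_1(b)$ and
\[
\max_{m\le k}m^{1/q}o_m^*(b)\lesssim\max_{m\le k}m^{1/q}\lambda_m(b).
\]
\end{prop}

\begin{proof}
If $\#Z=1$, then (b), (d) and connectedness give $\diam g(X)\lesssim\lambda$. This proves the first assertion. Next, Lemma \ref{largecubes} with $p=1$ shows that, for all positive integers $N$ and $l$,
\[
o_{Nl}^*(b)\lesssim\lambda_l(b)+\frac1{Nl}\sum_{m\le l}o_m^*(b).
\]
Let $S$ and $P$ be the left and right maxima in the statement. For $N\le m\le k$, we take $l=\lfloor m/N\rfloor$ and obtain
\[
m^{1/q}o_m^*(b)\le CN^{1/q}P+CN^{1/q-1}S.
\]
By the first assertion, this also holds for $m<N$. Since $S<\infty$, we can absorb the last term by fixing $N$ large.
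\end{proof}

\section{Upper and lower estimates of singular values}\label{est}

Neither (P) nor (L) is needed in this section.

\subsection{The upper estimate}

\begin{prop}\label{upper}
Let $p_0<p\le2$ and $b\in BMO$. Then
\[
s_k(C_{T,b})\lesssim\Big(\frac1k\sum_{m\le k}o_m^*(b)^p\Big)^{1/p}.
\]
\end{prop}

\begin{proof}
Let $\lambda>\lambda_k(b)$, and choose $Z$ with $\#Z\le k$ and $\|b\|_Z\le\lambda$. Construct $g$ using cutoffs with Lipschitz constant $1/r_i$. By \eqref{CRW}, $\|C_{T,b-g}\|\lesssim\lambda$.

The function $g$ is Lipschitz on bounded sets, so $G(x,y)=(g(y)-g(x))K(x,y)$ is locally integrable. We claim that $G$ represents $C_{T,g}$. Let $f,f'$ be bounded with bounded supports. Subtracting $g(x_I)$ from $g$ in each term, we find
\[
\sum_{I\in\D_j}|\langle C_{T,g}(f\one_{B_I}),f'\one_I\rangle|=O(\kappa^j)\qquad(j\to\infty).
\]
The complementary terms have separated supports and are given by the kernel. This proves the claim.

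The rectangles $W_I=I\times(B_{\hat I}\setminus B_I)$ partition the complement of the diagonal. Let $G_I$ be the operator with kernel $G\one_{W_I}$. Split $I$ into $O(2^{l\Delta})$ sets of diameter at most $2^{-l}r_I/4$, and freeze the first variable of $K$ on each set. By \eqref{standard}, this approximates $G_I$ by an operator of rank $O(2^{l\Delta})$, with Hilbert--Schmidt error $O(2^{-l\alpha}o_{\hat I}(g))$. Also $\|G_I\|_{S_2}\lesssim o_{\hat I}(g)$. Hence
\[
s_m(G_I)\lesssim m^{-1/2-\alpha/\Delta}o_{\hat I}(g),\qquad \|G_I\|_{S_p}\lesssim o_{\hat I}(g).
\]
The map $(F_I)\mapsto\sum_I\one_IF_I\one_{B_{\hat I}\setminus B_I}$ is a contraction from $\ell_1(S_1)$ to $S_1$. Since the $W_I$ are disjoint, it is also a contraction from $\ell_2(S_2)$ to $S_2$. By interpolation and Lemma \ref{largecubes}, the operator $\Phi=\sum_{\hat I\in\D_Z}G_I$ satisfies
\[
k\,s_k(\Phi)^p\le\|\Phi\|_{S_p}^p\lesssim k\lambda^p+\sum_{m\le k}o_m^*(b)^p.
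\]
By \eqref{inside}, the kernel of $C_{T,g}-\Phi$ is dominated by
\[
C\lambda\sum_i\one_{2B_i}(x)\one_{2B_i}(y)\frac{d(x,y)}{r_iV(x,y)}.
\]
Schur's test gives $\|C_{T,g}-\Phi\|\lesssim\lambda$. Now let $\lambda\downarrow\lambda_k(b)$, and bound $\lambda_k(b)$ by Lemma \ref{compare}.
\end{proof}

\subsection{The lower estimate}
We use the complex median theorem \cite[Theorem 1.5]{WZ}: for every finite measure on $\mathbb C$, there are two perpendicular lines such that each of the four closed quadrants carries at least $1/16$ of the mass.

\begin{prop}\label{lower}
If $A$ is large enough, then for all $b\in BMO$,
\[
\lambda_k(b)\lesssim\frac1k\sum_{m\le k}s_m(C_{T,b}).
\]
\end{prop}

\begin{proof}
Let $A_1$ be large and $A\ge3(A_1/c_0+1)$. Let $B=B(y_0,r)$ with $r\le3D/A$. Apply \eqref{nondeg} at the scale $A_1r$ to find $x_0$, and put $\tilde B=B(x_0,r)\subset\frac A3B$ and $K_0=K(x_0,y_0)$. By \eqref{standard}, $|K/K_0-1|\le CA_1^{-\alpha}$ on $\tilde B\times B$. Fix $A_1$ so that this is at most $1/4$. Then $|K_0|\approx\mu(B)^{-1}\approx\mu(\tilde B)^{-1}$.

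Apply the median theorem to the distribution of $b$ on $\tilde B$, and let $w$ be the common vertex of the quadrants. For one quadrant, its preimage $E$ in $B$ satisfies $\int_E|b-w|\ge\frac14\int_B|b-w|$. Let $F$ be the preimage in $\tilde B$ of the opposite quadrant, so that $\mu(F)\ge\mu(\tilde B)/16$. For $x\in F$ and $y\in E$, the numbers $b(y)-w$ and $w-b(x)$ lie in one fixed right-angled cone. Hence, for a fixed unimodular $\xi$,
\[
\operatorname{Re}\Big(\xi\,(b(y)-b(x))\frac{K(x,y)}{K_0}\Big)\ge\Big(\frac1{\sqrt2}-\frac14\Big)|b(y)-b(x)|\ge\frac14|b(y)-w|.
\]
Integration gives $|\langle C_{T,b}\one_E,\one_F\rangle|\gtrsim\mu(B)MO(b;B)$.

Thus there are unit vectors $e_B,e_B'$, supported in $\frac A3B$, with $|\langle C_{T,b}e_B,e'_B\rangle|\gtrsim MO(b;B)$. For $k$ balls as in the definition of $\beta_k^\circ$, they form two orthonormal systems. By Ky Fan's inequality, $k\beta_k^\circ(b)\lesssim\sum_{m\le k}s_m(C_{T,b})$. Lemma \ref{compare} completes the proof.
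\end{proof}

\section{Proof of Theorem \ref{main} and of Theorem \ref{metric} under (P)}\label{proofmain}

The averages in Section \ref{est} can be removed as soon as $\lambda_k$ decays regularly.

\begin{lem}\label{tauber}
Let $Q>p_0$ and $b\in BMO$. Suppose that
\begin{equation}\label{regular}
m^{1/Q}\lambda_m(b)\lesssim k^{1/Q}\lambda_k(b)\qquad\text{for all }m\le k.
\end{equation}
Then $s_k(C_{T,b})\approx\lambda_k(b)\approx\beta_k(b)\approx\zeta_k(b)$.
\end{lem}

\begin{proof}
We omit $b$ and $C_{T,b}$ from the notation. Proposition \ref{oscillation} gives $o_m^*\lesssim(k/m)^{1/Q}\lambda_k$ for $m\le k$. By Lemma \ref{compare}, $\lambda_k\approx\beta_k\approx\zeta_k$. By Proposition \ref{upper} with $p<Q$, we have $s_k\lesssim\lambda_k$. Since $Q>1$, it follows that $\sum_{m\le k}s_m\lesssim k\lambda_k$. For every integer $N\ge1$, Proposition \ref{lower} now yields
\[
N^{-1/Q}\lambda_k\lesssim\lambda_{Nk}\lesssim\frac1{Nk}\sum_{m\le k}s_m+s_k\lesssim N^{-1}\lambda_k+s_k.
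\]
Fixing $N$ large, we obtain $\lambda_k\lesssim s_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric} under {\rm(P)}]
It suffices to verify \eqref{regular}. Assume $A\ge6\Lambda$, where $\Lambda\ge1$ is as in \eqref{PI}. Let $\lambda>\lambda_k(b)$, and construct $g$ with Lipschitz cutoffs. Then $\Lip g\lesssim\lambda/r_i$ on active balls, and $\Lip g=0$ elsewhere.

Among $m\le k$ balls as in the definition of $\beta_m^\circ$, there is one, $B$ of radius $R$, such that $2\Lambda B$ contains the centres of at most $Ck/m$ active balls. An active ball with $r_i\le R$ that meets $\Lambda B$ is one of these. By (P), it satisfies
\[
\int_{B_i}(\Lip g)^Q\,d\mu\lesssim\lambda^Qr_i^{-Q}\mu(B_i)\lesssim\lambda^QR^{-Q}\mu(B).
\]
On the larger Whitney balls, $\Lip g\lesssim\lambda/R$. Hence \eqref{PI} gives
\[
MO(b;B)\le C\lambda+MO(g;B)\lesssim(k/m)^{1/Q}\lambda.
\]
Thus $\lambda_m(b)\le\beta_m^\circ(b)\lesssim(k/m)^{1/Q}\lambda_k(b)$.
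\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\R^n$ satisfies \eqref{AC} and (P) with $Q=n\ge2>p_0$, so only the last equivalence remains. The infimum is $\lesssim\zeta_k(b)$ by Theorem \ref{decRn}; for $Z=\emptyset$, take $g=0$. Conversely, the Poincar\'e inequality gives $\sum_\nu MO(g;B_\nu)^n\lesssim\|\nabla g\|_{L_n}^n$ for disjoint balls. Hence $\beta_k(b)\lesssim\|b-g\|_{BMO}+k^{-1/n}\|\nabla g\|_{L_n}$ for every $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ideals}]
Part (1) follows from Calkin's description of ideals by singular values, and (2) is contained in Theorem \ref{metric}. For (3), put $k_0=1$, and let $k_{l+1}$ be the first $k$ with $k\sigma_k^n\ge2k_l\sigma_{k_l}^n$. If there is none, put $k_{l+1}=\infty$ and stop. Let $b_l$ be $\sigma_{k_l}$ times a sum of $k_l$ translates of a fixed smooth bump. Take all translates, for all $l$, supported in disjoint unit balls, and put $b=\sum_lb_l$.

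For $k_l\le k<k_{l+1}$ we have $\sigma_k\approx(k_l/k)^{1/n}\sigma_{k_l}$. Since $\beta_{k_l}(b)\gtrsim\sigma_{k_l}$, part (2) gives $s_k(C_{T,b})\gtrsim\sigma_k$. The function $g=\sum_{l'\le l}b_{l'}$ satisfies $\|b-g\|_{L_\infty}\lesssim\sigma_k$ and $\|\nabla g\|_{L_n}^n\lesssim k\sigma_k^n$. This gives the reverse inequality.
\end{proof}

\section{Sufficiency of the combinatorial Loewner property}\label{suff}

In this section we assume (L). All scales $r$ are dyadic and at most $D/100$.

\begin{lem}\label{poincare}
There is $\Lambda\ge1$ such that, for every locally bounded Borel function $u$ and every ball $B$ of radius $R\ge r$,
\begin{equation}\label{dPI}
MO(u;B)^Q\lesssim\sum_{v\in V_r\cap\Lambda B}\big(\diam u(B(v,r))\big)^Q.
\end{equation}
If $b$ is locally integrable and the balls $\Lambda B_\nu$ have bounded overlap, then
\begin{equation}\label{variation}
\sum_\nu MO(b;B_\nu)^Q\lesssim\liminf_{r\to0}\E_r(b).
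\end{equation}
In particular, $\|b\|_{\dot W^Q}^Q\approx\liminf_{r\to0}\E_r(b)$.
\end{lem}

\begin{proof}
Let $\rho(v)=\diam u(B(v,r))$, and let $\nu$ be the measure with mass $\rho(v)^Q$ at each $v\in V_r$. Let $E,F\subset B(x,at)$ be disjoint continua of diameter at least $t\ge r$. If $a'$ is large in terms of $a$, then (L1), (L2) and subadditivity show that the curves joining $E$ to $F$ inside $B(x,a't)$ have modulus at least $c(2a)/2$. So one of them satisfies
\begin{equation}\label{join}
\diam u(\gamma)\le\rho(\gamma)\lesssim_a\nu(B(x,2a't))^{1/Q}.
\end{equation}

Let $t$ run over $r,2r,\dots,t_*$, where $t_*$ is the largest dyadic number not exceeding $\min(R,D/100)$. Put $e(x,t)=\nu(B(x,C_1t))^{1/Q}$, with $C_1$ large. For all $x$ and $t$, there is a curve $\gamma_{x,t}\subset B(x,Ct)$ of diameter at least $t$ with $\diam u(\gamma_{x,t})\lesssim e(x,t)$. For $t=r$, take a curve starting at $x$ and stopped at distance $r$; it meets boundedly many balls $B(v,r)$. For $t>r$, take two subcurves of a curve starting at $x$, crossing $R(x;0,t)$ and $R(x;2t,3t)$ respectively, and join them by \eqref{join}.

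Let $x_0$ be the centre of $B$ and let $x\in B$. Apply \eqref{join} to the pairs $\gamma_{x,t},\gamma_{x,2t}$ and to $\gamma_{x,t_*},\gamma_{x_0,t_*}$, whenever they are disjoint. For a fixed value $w$ of $u$ on $\gamma_{x_0,t_*}$, we get $|u(x)-w|\lesssim\sum_te(x,t)$. By Fubini's theorem and \eqref{RD},
\[
\fint_Be(x,t)^Q\,d\mu(x)\lesssim(t/t_*)^\theta\,\nu(\Lambda B),\qquad\Lambda=C_1+1.
\]
Summing over $t$ proves \eqref{dPI}.

Now let $u=\sum_vb_{B(v,r)}\one_{U_v}$. Then $\diam u(B(v,r))\lesssim MO(b;B(v,3r))$, and $u\to b$ in $L_1^{\rm loc}$ as $r\to0$. This gives \eqref{variation} for finite families, and hence for all families. The last assertion follows by taking the balls in \eqref{energy}.
\end{proof}

\begin{lem}\label{cutoff}
Every ball has a cutoff $\psi$ with $\|\psi\|_{\dot W^Q}\lesssim1$.
\end{lem}

\begin{proof}
Let $B=B(x,t)$ and $E=X\setminus\frac32B$. If $E$ is empty, take $\psi=1$. Otherwise let $r\le t/8$. By (L2), there is a weight $\rho$ with $\sum\rho^Q\lesssim1$ that is admissible for the curves joining $\frac54\overline B$ to $E$. Stopping curves when they reach $E$, we may assume that $\rho$ vanishes outside $B(x,\frac32t+r)$. Then $\psi_r=\sum_vu_E(v)\one_{U_v}$ is a cutoff for $B$. By \eqref{distance} and \eqref{dPI}, $\E_{r'}(\psi_r)\lesssim1$ for all $r'\ge r$. Let $\psi$ be a weak limit point of $\psi_r$ in $L_2$ as $r\to0$. After a change on a null set it is a cutoff, and each $\E_{r'}$ is weakly lower semicontinuous.
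\end{proof}

\begin{proof}[Proof of Theorem \ref{metric} under {\rm(L)}]
Denote the infimum in \eqref{Kmetric} by $\mathcal K_k$, and assume $A\ge3\Lambda$. By \eqref{variation}, $\lambda_k(b)\le\beta_k^\circ(b)\lesssim\mathcal K_k$.

Conversely, let $\lambda>\lambda_k(b)$, and apply Theorem \ref{decomposition} with the cutoffs of Lemma \ref{cutoff}. For small $r$, each ball $B(v,3r)$ lies either in some $2B_i$ or in a neighbourhood of a point of $Z$ on which $g$ is constant. So (b) and (d) give
\[
\E_r(g)\lesssim\lambda^Q\sum_{i\ \mathrm{active}}\ \sum_{i'\sim i}\E_r(\psi_{i'})\lesssim k\lambda^Q.
\]
By Lemma \ref{poincare}, $\|g\|_{\dot W^Q}\lesssim k^{1/Q}\lambda$. Thus $\mathcal K_k\approx\lambda_k(b)$. Since $k^{1/Q}\mathcal K_k$ is non-decreasing, \eqref{regular} holds and Lemma \ref{tauber} applies.

Finally, $k^{1/Q}\mathcal K_k\le\|b\|_{\dot W^Q}$. If $\sup_kk^{1/Q}\mathcal K_k<H$, then $b$ is a limit in $BMO$ of functions $g$ with $\|g\|_{\dot W^Q}\le H$. By Fatou's lemma, $\|b\|_{\dot W^Q}\le H$. This proves \eqref{endpoint}.
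\end{proof}

Together with Lemma \ref{cutoff}, this proves Corollary \ref{carpet}. It also shows that (L) implies conditions (i) and (ii) of Theorem \ref{converse}.

\section{Necessity of the combinatorial Loewner property}\label{nec}

Assume (i) and (ii), and let $\psi_B$ denote the cutoffs provided by (ii). Fix $p$ with $p_0<p<\min(2,Q)$. For an open set $U$ and $\tau>0$, define
\[
\N_\tau(f;U)=\tau^{Q-p}\sum_{I:\,B_I\subset U,\ o_I(f)>\tau}o_I(f)^p,\qquad \N(f;U)=\liminf_{\tau\to0}\N_\tau(f;U).
\]
We omit $U$ when $U=X$. This quantity serves as a local energy. Clearly $\N_{c\tau}(cf)=c^Q\N_\tau(f)$. If $o_I(f)\le\sum_{l\le N}o_I(f_l)$ on a collection of cubes, then the contributions of that collection satisfy
\begin{equation}\label{quasi}
\N_{N\tau}(f)\le N^Q\sum_{l\le N}\N_\tau(f_l).
\end{equation}
If $f$ is bounded with bounded support, then \eqref{RD} gives $\sum_{r_I\ge r_0}o_I(f)^p<\infty$ for every $r_0>0$. So only arbitrarily small cubes matter as $\tau\to0$. The same is true for bounded $f$ when $U$ is bounded. By (ii) and Propositions \ref{lower} and \ref{oscillation}, $o_k^*(\psi_B)\lesssim k^{-1/Q}$. Therefore
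\begin{equation}\label{Npsi}
\sup_{\tau>0}\N_\tau(\psi_B)\lesssim1.
\end{equation}
For an integer $J\ge1$, put $\eta_{B,J}=J^{-1}\sum_{j=1}^J\psi_{4^jB}$. This function equals $1$ on $4B$ and vanishes outside $2\cdot4^JB$. On a small ball at most one summand varies. Hence
\begin{equation}\label{Neta}
\limsup_{\tau\to0}\N_\tau(\eta_{B,J})\lesssim J^{1-Q}.
\end{equation}

\begin{lem}\label{median}
There is $\Lambda\ge1$ with the following property. Let $f$ be bounded and real-valued, and let $B',B''\subset B$ be balls of radius at least a quarter of that of $B$. If $m'$ and $m''$ are medians of $f$ on $B'$ and $B''$, then
\[
|m'-m''|^Q\lesssim\N(f;\Lambda B).
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{global}
\|u\|_{BMO}^Q\lesssim\N(u)\qquad\text{for bounded }u.
\end{equation}
Let $u$ be non-constant and $\tau<o_1^*(u)$. We may assume that $H=\tau^{-Q}\N_\tau(u)$ is finite; note that $H\ge1$. Take $k=\lceil H\rceil$. Then $\sum_{m\le k}o_m^*(u)^p\le(k+H)\tau^p$, so $s_k(C_{T,u})\lesssim\tau$ by Proposition \ref{upper}. By Propositions \ref{oscillation} and \ref{lower}, followed by (i),
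\[
\|u\|_{BMO}\lesssim\|C_{T,u}\|\lesssim k^{1/Q}\tau\lesssim\N_\tau(u)^{1/Q}.
\]
This proves \eqref{global}.

Suppose now that $m'<m''$, and put $f_1=\min\big(1,(f-m')_+/(m''-m')\big)$. This function is $0$ on at least half of $B'$ and $1$ on at least half of $B''$. Hence $u=f_1\eta_{B,J}$ has $\|u\|_{BMO}\gtrsim1$, uniformly in $J$. We have $o_I(u)\le o_I(f_1)+o_I(\eta_{B,J})$, and the small cubes with $o_I(u)\ne0$ have $B_I\subset4^{J+1}B$. By \eqref{global}, \eqref{quasi} and \eqref{Neta},
\[
1\lesssim(m''-m')^{-Q}\N(f;4^{J+1}B)+J^{1-Q}.
\]
It remains to fix $J$ large.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{converse}]
\emph{Proof of {\rm(L2)}.} Let $B=B(x,t)$ and $r\le t$. For $v\in V_r$, let $m_v$ be a median of $\eta=\eta_{B,J}$ on $B(v,r)$. Put $\rho(v)=\max_{d(v,w)<2r}|m_v-m_w|$. Consider a curve joining $\overline B$ to $X\setminus4^{J+1}B$. It meets a chain of distinct, consecutively intersecting balls $B(v,r)$, the first with $m_v=1$ and the last with $m_v=0$. So $\rho$ is admissible for such curves. By Lemma \ref{median}, bounded overlap and \eqref{Neta},
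\[
\sum_v\rho(v)^Q\lesssim\sum_v\N(\eta;B(v,3\Lambda r))\lesssim\N(\eta)\lesssim J^{1-Q}.
\]
This gives $\omega(a)\to0$. For a fixed $a>1$, cover $\overline B$ by boundedly many balls of radius $t'=\min(1,a-1)t/100$ centred in $\overline B$. If $r\le t'$, use subadditivity and the case $J=1$. If $r>t'$, take $\rho(v)=1$ when $B(v,r)$ meets $\overline B$, and $0$ otherwise. Thus $\omega(a)<\infty$.

\emph{Proof of {\rm(L1)}.} Let $E,F,t,r,a$ be as in (L1), and let $\rho$ be admissible with $\sum\rho^Q=\sigma^Q<\infty$. With $\psi_v=\psi_{B(v,r)}$, define
\[
g=\sum_vu_E(v)\psi_v\Big/\sum_v\psi_v.
\]
We have $u_E\lesssim\sigma$ on $E$ and $u_E=1$ on $F$. By \eqref{distance}, $g\le C\sigma$ on $B(x,r)$ for $x\in E$, and $g\ge1-C\sigma$ on $B(y,r)$ for $y\in F$. Again by \eqref{distance},
\[
|g(x)-g(y)|\lesssim\tilde\rho(v)\sum_{d(w,v)<4r}|\psi_w(x)-\psi_w(y)|,\qquad x,y\in B(v,2r).
\]
Let $\nu$ be the measure with mass $\tilde\rho(v)^Q$ at each $v$, so that $0<\nu(X)\lesssim\sigma^Q$. From \eqref{quasi} and \eqref{Npsi} we get
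\begin{equation}\label{Ng}
\N(g;B(x,s))\lesssim\nu(B(x,2s)),\qquad s\ge r.
\end{equation}

Let $x_E\in E$ and $x_F\in F$ realize $d(E,F)$. There is $x\in E\cap B(x_E,t)$ with
\[
\nu(B(x,s))\le100\,\nu(X)\,s/t\qquad\text{for all }s>0.
\]
Otherwise, the $5r$-covering lemma would cover $E\cap B(x_E,t)$ by balls of total diameter at most $t/10$. This is impossible, because the image of that set under $d(\cdot,x_E)$ contains $[0,t/2)$. Choose $y\in F\cap B(x_F,t)$ in the same way.

Let $s_*\approx(a+2)t$ be dyadic with $s_*\ge(a+2)t\ge d(x,y)$. By Lemma \ref{median}, we compare the medians of $g$ on consecutive balls $B(x,s)$, $s=r,2r,\dots,s_*$, then on $B(x,s_*)$ and $B(y,s_*)$, and then on consecutive balls $B(y,s)$. With \eqref{Ng}, this yields
\[
1-C\sigma\lesssim\sum_{s\le s_*}\big(\sigma^Qs/t\big)^{1/Q}\lesssim_a\sigma.
\]
Hence $\sigma\gtrsim_a1$, which is (L1).

\emph{The Ahlfors regular case.} Suppose that $\mu(B(x,r))\approx r^Q$ for $r\le D$, and drop the assumptions (i) and (ii). Let $\psi$ be a cutoff for $B(x,t)$ with Lipschitz constant $1/t$. In a generation with $r_I\le t$, at most $C(t/r_I)^Q$ cubes have $o_I(\psi)\ne0$, and each has $o_I(\psi)\lesssim r_I/t$. In a generation with $r_I>t$ there are boundedly many such cubes, and $o_I(\psi)\lesssim(t/r_I)^{Q/2}$. So $o_k^*(\psi)\lesssim k^{-1/Q}$, and Proposition \ref{upper} gives (ii).

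If \eqref{PI} holds, then (i) follows from Theorem \ref{metric}. Conversely, (i) now implies (L), and hence \eqref{dPI}. For Lipschitz $g$ this gives
\[
MO(g;B)^Q\lesssim\int_{2\Lambda B}\Big(\sup_{d(y,x)<2r}\frac{|g(y)-g(x)|}r\Big)^Q\,d\mu(x).
\]
The integrand is uniformly bounded. Letting $r\to0$, we obtain $MO(g;B)^Q\lesssim\int_{2\Lambda B}(\Lip g)^Q\,d\mu$, which gives \eqref{PI}.
\end{proof}

\end{document}
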